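\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}

\begin{document}
\title[Explicit densities of ordinary primes]{Explicit densities of ordinary primes for Ramanujan's tau function and for eigenforms of level one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A prime $p$ is ordinary for Ramanujan's function $\Delta$ if $p\nmid\tau(p)$. Such primes are expected to have density one, and Wang, Yi and Zhang recently showed that their lower density exceeds $1/500$. We prove that for every cuspidal Hecke eigenform of level one and weight $k$, the ordinary primes have lower natural density greater than $\frac{4}{25(k-2)}$ and lower logarithmic density greater than $\frac{6}{25(k-2)}$. For $\Delta$ the first bound is $2/125$, eight times the previous one. The proof estimates a determinant of Fourier coefficients at every place. It uses the $2$-adic continuation of a primitive of the eigenform through the supersingular region, and congruences for quasi-modular forms modulo odd primes. As an application, the number of $n\le x$ with $\tau(n)\neq0$ and $n\mid\tau(n)$ is $O(x/(\log x)^{3/125})$.
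\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $q=e^{2\pi iz}$, where $z$ lies in the upper half plane $\mathcal H$. Ramanujan's function $\tau(n)$ is given by the expansion
\begin{align}
\Delta(z)=q\prod_{n=1}^\infty(1-q^n)^{24}=\sum_{n=1}^\infty\tau(n)q^n.
\end{align}
A prime $p$ is called ordinary for $\Delta$ if $p\nmid\tau(p)$. Lygeros and Rozier \cite{LR} found that the only primes below $10^{10}$ that fail to be ordinary are
\begin{align}
2,\quad 3,\quad 5,\quad 7,\quad 2411,\quad 7758337633.
\end{align}
A heuristic of Gouv\^ea \cite{Gouvea} suggests that there are about $\log\log x$ exceptions up to $x$, and Laptyeva and Murty \cite{LM} asked whether the exceptions have density zero.

The same notion makes sense for any normalized Hecke eigenform
\begin{align}
f(z)=\sum_{n=1}^\infty a(n)q^n\in S_k(\SL(2,\Z)).
\end{align}
Let $K$ be the number field generated by the $a(n)$, and put
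\begin{align}\label{of-defn}
o_f(p):=\frac{1}{[K:\Q]}\#\{\iota:K\hookrightarrow\C_p\ :\ |\iota(a(p))|_p=1\}.
\end{align}
We call $p$ ordinary for $f$ if $o_f(p)>0$. These are the primes at which Hida's theory \cite{Hida} places $f$ in a $p$-adic family. Since $o_f(p)\le1$, a lower bound for the mean of $o_f(p)$ is also a lower bound for the density of ordinary primes.

For newforms of weight $2$ or $3$ without complex multiplication, the ordinary primes have density one (see Gee \cite[Lemma 3.2]{Gee}). The reason is that Deligne's bound leaves only finitely many possibilities for an algebraic integer $a(p)/p$. This is no longer so in higher weight, and Boxer, Calegari, Gee, Newton and Thorne \cite[\S1.1]{BCGNT} recorded that even the infinitude of ordinary primes was unknown. Calegari, Dimitrov and Tang \cite[\S15.5]{CDT} related that question to the denominators of the Eichler integral of $\Delta$.

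In December 2026, Wang, Yi and Zhang \cite{WYZ} answered it for $\Delta$ by proving that
\begin{align}\label{WYZ-bound}
\liminf_{x\to\infty}\frac{\#\{p\le x:p\nmid\tau(p)\}}{\pi(x)}>\frac1{500}.
\end{align}
They observed that only ordinary primes occur in the denominators of $\tau(n)/n$. From these numbers they built a nonzero determinant that is small both $2$-adically and as a real number, so that its denominator has to be large. They also remarked that other columns and finer estimates should improve the constant.

Our purpose is to obtain a much larger constant, together with an explicit dependence on the weight. We show that every normalized eigenform $f\in S_k(\SL(2,\Z))$ satisfies (see Theorem \ref{thm-main})
\begin{align}
\liminf_{x\to\infty}\frac1{\pi(x)}\sum_{p\le x}o_f(p)&>\frac{4}{25(k-2)},\label{intro-natural}\\
\liminf_{x\to\infty}\frac1{\log\log x}\sum_{p\le x}\frac{o_f(p)}p&>\frac{6}{25(k-2)}.\label{intro-log}
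\end{align}
For $f=\Delta$, the bound \eqref{intro-natural} reads
\begin{align}
\liminf_{x\to\infty}\frac{\#\{p\le x:p\nmid\tau(p)\}}{\pi(x)}>\frac2{125},
\end{align}
which is eight times \eqref{WYZ-bound}. After summing over $f$ we get a bound that does not depend on the weight: whenever $S_k(\SL(2,\Z))\ne0$, its $p$-ordinary part has dimension greater than $1/150$ on average over $p$ (see Corollary \ref{cor-rank}). From \eqref{intro-log} we also deduce that (see Theorem \ref{thm-divides})
\begin{align}
\#\{n\le x:\tau(n)\ne0,\ n\mid\tau(n)\}\ll\frac{x}{(\log x)^{3/125}}.
\end{align}
These results fall well short of density one, and that conjecture remains open.

We take from \cite{WYZ} the general shape of the determinant, the use of Shidlovskii's lemma, the construction of a $2$-adic primitive near the cusp, and the way a radius of convergence is turned into divisibility. The improvement has three main sources.

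First, we continue the $2$-adic primitive from a disc about the cusp across the whole supersingular region. Second, we show that the determinant is also highly divisible by odd primes, because a quasi-modular form of weight $2$ is congruent modulo $p$ to a quotient of modular forms. Third, we bound the real size of the determinant by the double integral of Bost and Charles \cite{BC}, which we evaluate on $\Gamma_0(4)$. With these estimates it is enough to use columns that are linear in three primitives of $f$, and this keeps the denominators small.

The sections are arranged by the place at which the determinant is estimated. Section \ref{sec-det} constructs the determinant and locates its rows. Sections \ref{sec-2}, \ref{sec-odd} and \ref{sec-arch} treat the prime $2$, the odd primes and the archimedean places, respectively. In Section \ref{sec-density} we combine these estimates through the product formula and come back to $\tau(n)$.

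\section{Quasi-modular forms on $\Gamma_0(4)$ and the determinant $D_n$}\label{sec-det}
From here on $f$ is a fixed normalized eigenform in $S_k(\SL(2,\Z))$, and
\[w:=k-2.\]
Thus $w$ is even and $w\ge10$. Implied constants may depend on $f$. We write $y_+=\max(y,0)$.

\subsection{Theta functions and three primitives}
Let $\Theta=q\frac{d}{dq}$, and let
\[\theta_2=\sum_{i\in\Z}q^{(i+1/2)^2},\qquad\theta_3=\sum_{i\in\Z}q^{i^2},\qquad\theta_4=\sum_{i\in\Z}(-1)^iq^{i^2}.\]
We put
\begin{align}
A:=\theta_3^2,\qquad s:=\frac{\theta_2^2}{\theta_3^2},\qquad\lambda:=s^2,\qquad t:=\frac{\lambda}{16},\qquad X:=\frac{\Theta A}{A^3}.
\end{align}
The following facts are classical; see \cite[Chapter 17]{Berndt}. The function $A$ is a modular form of weight $1$ on $\Gamma_1(4)$ with no zeros in $\mathcal H$. The group $\Gamma_0(4)$ has no elliptic points, and $\lambda$ identifies $\Gamma_0(4)\backslash\mathcal H$ with $\C\setminus\{0,1\}$. We have
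\[A\in1+q\Z[[q]],\quad s\in4q^{1/2}(1+q\Z[[q]]),\quad t\in q+q^2\Z[[q]],\quad X\in q\Z[[q]],\]
and
\begin{align}\label{A-series}
A=\sum_{i=0}^\infty\binom{2i}{i}^2t^i,\qquad j=\frac{16(1+14\lambda+\lambda^2)^3}{\lambda(1-\lambda)^4}.
\end{align}
The derivation $\partial:=A^{-2}\Theta$ satisfies
\begin{align}\label{system}
\partial\lambda=\lambda(1-\lambda),\qquad\partial A=AX,\qquad\partial X=\tfrac14\lambda(1-\lambda)-X^2,
\end{align}
the last identity being the hypergeometric equation for $A$. We set $\nabla:=\partial+wX$, so that $\Theta(A^w\Phi)=A^k\nabla\Phi$.

The substitutions $q\mapsto q^{1/2}$ and $q\mapsto-q$ act by
\begin{align}
\lambda&\mapsto\frac{4s}{(1+s)^2},& A&\mapsto(1+s)A,& X&\mapsto\frac{2X+s(1-s)}{(1+s)^2},\label{Landen}\\
\lambda&\mapsto\frac{\lambda}{\lambda-1},& A^2&\mapsto(1-\lambda)A^2,& X&\mapsto\frac{X-\lambda/2}{1-\lambda},\label{sign}
\end{align}
respectively. In each line the third formula follows from the second by logarithmic differentiation.

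For $\gamma\in\Gamma_1(4)$ with bottom row $(c,d)$ we have
\begin{align}\label{X-transform}
A(\gamma z)=(cz+d)A(z),\qquad X(\gamma z)=X(z)+\frac{c}{2\pi i(cz+d)A(z)^2}.
\end{align}
So $X$ takes infinitely many values on every orbit of a congruence subgroup. It is therefore transcendental over the field of modular functions of that subgroup.

We define
\begin{align}
f^-:=\sum_{l\text{ odd}}a(l)q^l,\qquad G(q):=\sum_{l\text{ odd}}\frac{a(l)}lq^l,
\end{align}
and three elements of $K[[q]]$ by
\begin{align}\label{Phi-defn}
\Phi_1:=\frac{G(q)}{A^w},\qquad\Phi_2:=\frac{4G(q^{1/2})}{sA^w},\qquad\Phi_3(q):=\Phi_2(-q).
\end{align}
Under every embedding of $K$ in $\C$ they are holomorphic for $|q|<1$.

Since $\Theta G=f^-$ is a cusp form on $\Gamma_0(4)$, it lies in $A^kK[\lambda]$. The series $f^-(q^{1/2})$ is odd in $q^{1/2}$, so by \eqref{Landen} it lies in $sA^kK(\lambda)$. Together with \eqref{sign}, this gives
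\begin{align}\label{Phi-ODE}
\nabla\Phi_\nu\in K(\lambda)\Phi_\nu+K(\lambda),\qquad\nu=1,2,3.
\end{align}

\begin{lemma}\label{lem-indep}
The series $1,\Phi_1,\Phi_2,\Phi_3$ are linearly independent over $\C(t,X)$.
\end{lemma}
\begin{proof}
Regard $G_1=G(q)$, $G_2=G(q^{1/2})$ and $G_3=G(iq^{1/2})$ as functions on $\mathcal H$. Choose a congruence subgroup $\Gamma\subset\Gamma_1(4)$ for which $s(z)$ and $s(z+\frac12)$ are modular functions and the $\Theta G_\nu$ are cusp forms of weight $k$. Let $\mathcal F$ be the field of modular functions for $\Gamma$, and let $\mathcal K=\mathcal F(A,X)$. This field is stable under $\Theta$, and it contains $\Theta G_\nu$ and $\Phi_\nu/G_\nu$. It suffices to show that $1,G_1,G_2,G_3$ are linearly independent over $\mathcal K$.

The forms $\Theta G_\nu$ are linearly independent over $\C$. Indeed, the first has integral exponents and the other two do not. If those two were proportional, then $a(l)$ would vanish for all $l\equiv3\pmod4$, since $a(1)=1$. Then $f$ would have complex multiplication by $\Q(i)$, which is impossible in level one \cite{Ribet}.

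Suppose that $\sum b_\nu G_\nu\in\mathcal K$ with $b_\nu\in\mathcal K$ not all zero. As in Ostrowski's classical argument, we take such a relation with the fewest terms and normalize one coefficient to be $1$. Applying $\Theta$ gives a shorter relation, so all the $b_\nu$ are constants. Hence there is a holomorphic function $F\in\mathcal K$ for which $g=\Theta F$ is a nonzero cusp form of weight $k$ on $\Gamma$.

Write $F$ as a quotient of two elements of $\mathcal F[A,X]$. Fix $z_0$ at which all their coefficients are finite and the denominator is nonzero. By \eqref{X-transform} there is a rational function $R$ on $\C^2$ such that $F(\gamma z_0)=R(c,d)$ for all $\gamma\in\Gamma$ whose bottom row $(c,d)$ avoids a certain curve. For $\beta\in\Gamma$, computing $F(\gamma\beta z_0)-F(\gamma z_0)$ as an integral gives
\begin{align}\label{cocycle}
R((c,d)\beta)-R(c,d)=2\pi i\int_{z_0}^{\beta z_0}g(z)(cz+d)^w\,dz.
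\end{align}
This holds on a Zariski dense set of $(c,d)$, and hence identically.

The right side of \eqref{cocycle} is a polynomial, so the polar curve of $R$ is invariant under $\Gamma$. But $\Gamma$ is Zariski dense in $\SL(2,\C)$, which leaves no curve in $\C^2$ invariant. Thus $R$ is a polynomial. Taking the homogeneous part of degree $w$ in \eqref{cocycle}, we find that the period cocycle of $g$ is a coboundary. By the Eichler--Shimura theorem \cite[Theorem 8.4]{Shimura} this forces $g=0$, a contradiction.
\end{proof}

\subsection{The determinant and its rows}
\begin{defn}
Let $\psi_1,\dots,\psi_M$ be linearly independent power series in $q$ over a field. The nonzero elements of their span have exactly $M$ different orders $v_1<\dots<v_M$ at $q=0$. We put
\[D(\psi_1,\dots,\psi_M):=\det\big([q^{v_i}]\psi_l\big)_{1\le i,l\le M}.\]
\end{defn}
This number is the determinant of the $\psi_l$ with respect to any basis of the shape $q^{v_i}+O(q^{v_i+1})$. In particular it is nonzero. Neither it nor the $v_i$ change when all the $\psi_l$ are multiplied by the same series $1+O(q)$.

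We fix the parameters
\begin{align}\label{parameters}
r_0:=\tfrac52w,\qquad r_1:=\tfrac32w=r_0-w,\qquad m:=r_0+3r_1=7w,
\end{align}
and let $\varphi_1,\dots,\varphi_m$ be the series
\begin{align}
X^e\quad(0\le e<r_0),\qquad X^e\Phi_\nu\quad(0\le e<r_1,\ \nu=1,2,3).
\end{align}
They are linearly independent over $\C(t)$, by Lemma \ref{lem-indep} and the transcendence of $X$. For an even positive integer $n$ we set $M=mn$ and
\begin{align}
D_n:=D\big(t^i\varphi_l:0\le i<n,\ 1\le l\le m\big)\in K^\times.
\end{align}
The symbols $v_1,\dots,v_M$ will always denote the orders belonging to $D_n$, and all limits in $n$ are taken through even integers. To locate the $v_i$ we use Shidlovskii's lemma.

\begin{lemma}\label{lem-Shid}
(Cf.\ \cite[Chapter 3]{Shid}, \cite[Theorem 3.2.8]{CDT}.) Let $y_1,\dots,y_m\in\C[[t]]$ be linearly independent over $\C(t)$, and suppose that their $\C(t)$-span is stable under $d/dt$. Then there is a constant $C$ such that
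\[\ord_{t=0}\sum_{l=1}^mP_ly_l\le mn+C\]
for all $n$ and all polynomials $P_l$ of degree less than $n$, not all zero.
\end{lemma}

\begin{prop}\label{prop-rows}
We have $v_i=i+O(1)$, uniformly in $n$ and $1\le i\le M$.
\end{prop}
\begin{proof}
By \eqref{system}, the $\C(t)$-span of the $A^{r-1}X^e$ with $0\le e<r$ is stable under $\partial$ for every $r$. Now
\[A^{r_0-1}X^e\Phi_\nu=(A^{r_1-1}X^e)(A^w\Phi_\nu),\]
so \eqref{Phi-ODE} shows that the span of the $A^{r_0-1}\varphi_l$ is stable as well. Lemma \ref{lem-Shid} gives $v_M\le M+C$. The $v_i$ are increasing nonnegative integers, and therefore $i-1\le v_i\le i+C$.
\end{proof}

\section{$2$-adic properties of $D_n$}\label{sec-2}
In this section we fix an embedding $\overline\Q\hookrightarrow\C_2$, and $|\cdot|$ is the $2$-adic absolute value with $|2|=1/2$. We consider the following regions of the $\lambda$-line:
\begin{align}
W&:=\{|\lambda|<16,\ |1-\lambda|>1/16\}=\Big\{\Big|\frac{\lambda^2}{1-\lambda}\Big|<16\Big\},\\
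W^\circ&:=\{\lambda\in W:|\lambda|>1/16\}.
\end{align}
We write $\mathcal O(W)$ and $\mathcal O(W^\circ)$ for their rings of rigid analytic functions over $\C_2$. Treating $X$ as an indeterminate, we let $\partial$ and $\nabla$ act on polynomials in $X$ over these rings by \eqref{system}.

\subsection{A primitive on the supersingular region}
\begin{lemma}\label{lem-j}
We have $|j|<1$ on $W^\circ$.
\end{lemma}
\begin{proof}
We use \eqref{A-series}. If $|\lambda|>1$, then $|j|=|\lambda|/16<1$. If $|\lambda|\le1$ and $|1-\lambda|=1$, then $|j|\le1/(16|\lambda|)<1$. In the remaining case $\mu=|1-\lambda|$ lies in $(1/16,1)$. Since $1+14\lambda+\lambda^2=(1-\lambda)^2+16\lambda$, we then have
\[|j|\le\frac{\max(\mu^6,2^{-12})}{16\mu^4}<1.\qedhere\]
\end{proof}

The next lemma is an explicit instance of Dwork's principle that the solutions of a Picard--Fuchs equation converge on a whole residue disc of good reduction.

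\begin{lemma}\label{lem-ss}
There exists $\Phi^\circ\in\mathcal O(W^\circ)[X]$ of degree at most $w$ such that $\nabla\Phi^\circ=f/A^k$.
\end{lemma}
\begin{proof}
We pass to level $3$. Let
\[\mathsf a=\sum_{i,l\in\Z}q^{i^2+il+l^2},\qquad\mathsf c=3q^{1/3}\prod_{l=1}^\infty\frac{(1-q^{3l})^3}{1-q^l},\qquad\alpha=\frac{\mathsf a}{\mathsf c}.\]
The functions $\mathsf a$ and $\mathsf c$ are modular forms of weight $1$ on $\Gamma(3)$. From \cite{BBG} we have
\begin{gather*}
E_4=\mathsf c^4\alpha(\alpha^3+8),\qquad E_6=\mathsf c^6(\alpha^6-20\alpha^3-8),\\
3\Theta\alpha=(1-\alpha^3)\mathsf c^2,\qquad\mathsf a={}_2F_1(\tfrac13,\tfrac23;1;\alpha^{-3}).
\end{gather*}
The first line shows that $f=\mathsf c^kP(\alpha)$ for some $P\in K[\alpha]$, and that
\[j=\frac{27\alpha^3(\alpha^3+8)^3}{(\alpha^3-1)^3}.\]
In particular, $|j|<1$ implies $|\alpha|<1$. The second line shows that
\[\mathcal D:=3\mathsf c^{-2}\Theta=(1-\alpha^3)\frac d{d\alpha},\]
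and that $\mathsf c$ is a solution of
\begin{align}\label{Hesse}
\mathcal D^2y=\alpha(1-\alpha^3)y.
\end{align}
Hence $S:=\mathcal D\mathsf c/\mathsf c$ satisfies $\mathcal DS=\alpha(1-\alpha^3)-S^2$.

A series $\sum c_i\alpha^i$ solves \eqref{Hesse} when $c_2=0$ and $(i+2)(i+3)c_{i+3}=(i+1)^2c_i$. This gives two solutions
\[y_1=1+O(\alpha^3),\qquad y_2=\alpha+O(\alpha^4),\qquad\text{with }y_1\mathcal Dy_2-y_2\mathcal Dy_1=1.\]
For a fixed positive integer $b$, the product $\prod_{i<l}(3i+b)$ has $2$-adic order $l+O(\log l)$. So $y_1$ and $y_2$ converge for $|\alpha|<1$.

Treat $S$ as an indeterminate and put $\ell_i=y_iS-\mathcal Dy_i$. Then
\[\mathcal D\ell_i=-S\ell_i,\qquad y_2\ell_1-y_1\ell_2=1.\]
For $0\le b\le w$, let $g_b(\alpha)$ be a termwise antiderivative of
\[3\binom wb\frac{P(\alpha)\,y_2^b(-y_1)^{w-b}}{1-\alpha^3}.\]
It also converges for $|\alpha|<1$. The polynomial $\Psi=\sum_bg_b\ell_1^b\ell_2^{w-b}$ has degree at most $w$ in $S$, and
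\begin{align}\label{Psi-eq}
(\mathcal D+wS)\Psi=3P(\alpha)(y_2\ell_1-y_1\ell_2)^w=3P(\alpha).
\end{align}

We now transport $\Psi$ to the $\lambda$-line. The affine modular curve $Y(12)$ over $\overline\Q$ is a finite \'etale Galois cover of the $\lambda$-line with $0,1,\infty$ removed. The functions $\alpha$ and $\beta=\mathsf c^2/A^2$ are regular on it, and $\beta$ is a unit. In the polynomial ring in $X$ over its coordinate ring we have
\[S=\frac3\beta\Big(X+\frac{\partial\beta}{2\beta}\Big),\qquad\partial\alpha=\frac\beta3\mathcal D\alpha,\qquad\partial S=\frac\beta3\mathcal DS.\]
By Lemma \ref{lem-j}, $|\alpha|<1$ on the inverse image of $W^\circ$. Thus $\beta^{w/2}\Psi$ is a polynomial in $X$ of degree at most $w$ whose coefficients are analytic there. By \eqref{Psi-eq},
\[\nabla(\beta^{w/2}\Psi)=\beta^{k/2}P(\alpha)=f/A^k.\]
The Galois group of the cover acts on the coefficients and commutes with $\nabla$. The average of $\beta^{w/2}\Psi$ over this group is the required $\Phi^\circ$.
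\end{proof}

\subsection{Analytic continuation of $\Phi_1$, $\Phi_2$ and $\Phi_3$}
Let $\mathcal N\subset\C_2[[q]]$ be the set of $q$-expansions of the sums $\sum_{e=0}^wc_e(\lambda)X^e$ with $c_e\in\mathcal O(W)$. Here each $c_e$ is expanded in its Taylor series at $\lambda=0$.

\begin{prop}\label{prop-continue}
We have $\Phi_1,\Phi_2,\Phi_3\in\mathcal N$.
\end{prop}
\begin{proof}
We first treat $\Phi_1$, in coordinates adapted to $q\mapsto-q$. Put
\begin{gather*}
\xi=\frac{\lambda}{2-\lambda},\qquad\mathcal E=\frac{\theta_3^4+\theta_4^4}2=\frac{A^2}{1+\xi},\\
Y=\frac{\Theta\mathcal E}{2\mathcal E^2}=(1+\xi)X-\frac{\xi(1-\xi)}2.
\end{gather*}
The involution $\sigma$ given by \eqref{sign} sends $\xi$ to $-\xi$, fixes $\mathcal E$ and $Y$, and preserves $W$ and $W^\circ$. By \eqref{system}, the derivation $\delta=\mathcal E^{-1}\Theta$ satisfies
\[\delta\xi=\xi(1-\xi^2),\qquad\delta Y=\tfrac34\xi^2(1-\xi^2)-Y^2.\]
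The operator $\mathcal L=\delta+wY$ commutes with $\sigma$, and
\[\mathcal L\big((1+\xi)^{w/2}\Phi\big)=(1+\xi)^{k/2}\nabla\Phi.\]
The forms $\mathcal E$ and $\xi\mathcal E$ generate the ring of modular forms on $\Gamma_0(4)$. So $f=\mathcal E^{k/2}Q(\xi)$ for a polynomial $Q$, and $f^-=\mathcal E^{k/2}Q^-(\xi)$, where $Q^-$ is the odd part of $Q$.

Let $\mathcal B$ be the Banach space of Laurent series
\[\sum_{e=0}^w\sum_{i\text{ odd}}c_{i,e}\xi^iY^e\]
that converge on the circle $|\xi|=1/4$, with norm $\max|c_{i,e}|4^{-i}2^{-e}$. Let $\mathcal B^+$ be the closed subspace in which only $i>0$ occurs. We have
\begin{align*}
\mathcal L(\xi^iY^e)={}&i\xi^iY^e-i\xi^{i+2}Y^e+(w-e)\xi^iY^{e+1}\\
&+\tfrac34e\,\xi^{i+2}(1-\xi^2)Y^{e-1}.
\end{align*}
Since $i$ is odd, the first term defines a surjective isometry. The other terms define an operator of norm at most $1/2$. Therefore $\mathcal L$ is bijective on both $\mathcal B$ and $\mathcal B^+$.

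Let $\Psi\in\mathcal B^+$ solve $\mathcal L\Psi=Q^-$. The $q$-series $\mathcal E^{w/2}\Psi$ has no constant term and its $\Theta$-derivative is $f^-$, so it equals $G$. Thus $\Phi_1$ is the $q$-expansion of $(1+\xi)^{-w/2}\Psi$. This is a polynomial in $X$ whose coefficients are analytic on $|\xi|\le1/4$, that is, on $|\lambda|\le1/8$.

Next take $\Phi^\circ$ from Lemma \ref{lem-ss}, and put
\[\Phi^\flat=\tfrac12\big(\Phi^\circ-(1-\lambda)^{w/2}\sigma\Phi^\circ\big)\in\mathcal O(W^\circ)[X].\]
As $1-\lambda=(1-\xi)/(1+\xi)$, the product $(1+\xi)^{w/2}\Phi^\flat$ is the $\sigma$-odd part of $(1+\xi)^{w/2}\Phi^\circ$. Its restriction to $|\xi|=1/4$ therefore lies in $\mathcal B$ and is mapped to $Q^-$ by $\mathcal L$. By injectivity this restriction is $\Psi$. So the coefficients of $(1+\xi)^{-w/2}\Psi$ and of $\Phi^\flat$ agree on $|\lambda|=1/8$, and they glue to elements of $\mathcal O(W)$. This proves $\Phi_1\in\mathcal N$.

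For $\Phi_2$, suppose that $\lambda=s^2\in W$, and let $\lambda'=4s/(1+s)^2$. Then
\[\Big|\frac{\lambda'^2}{1-\lambda'}\Big|=\Big|\frac{16\lambda}{(1-\lambda)^2}\Big|<16,\]
so $\lambda'\in W$. Applying \eqref{Landen} to $G=A^w\Phi_1$, we obtain
\[G(q^{1/2})=A^w\sum_{e=0}^w\tilde c_e(s)X^e,\]
where the $\tilde c_e$ are analytic on $\{s:s^2\in W\}$. The left side and $s$ are odd in $q^{1/2}$, while $A$ and $X$ are even. Hence we may replace each $\tilde c_e$ by its odd part, which lies in $s\,\mathcal O(W)$. Thus $\Phi_2\in\mathcal N$.

Finally, \eqref{sign} shows that $\mathcal N$ is stable under $q\mapsto-q$, and so $\Phi_3\in\mathcal N$.
\end{proof}

\begin{rem}
The construction of $\Psi$ from the oddness of the exponents is the argument of \cite[Proposition 4.1]{WYZ}. Overconvergence to some radius is also a consequence of Coleman's theory \cite{Coleman}. The extension to all of $W$ gives the radius $2^{12}$ in the variable $u$ below. The same radius occurs for $2$-adic Eisenstein series in the work of Calegari \cite{Calegari}.
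\end{rem}

\subsection{The power of $2$ in $D_n$}
\begin{theorem}\label{thm-2adic}
For every embedding of $K$ in $\C_2$ we have
\[\ord_2D_n\ge\big(\tfrac{189}5w-o(1)\big)n^2.\]
\end{theorem}
\begin{proof}
Let
\[u=\frac{t^2}{1-16t}=\frac{\lambda^2}{256(1-\lambda)}\in q^2\Z[[q]].\]
Then $W$ is the double cover of the disc $|u|<2^{12}$ defined by $t^2+16ut-u=0$. So every element of $\mathcal O(W)$ has the form $g_0(u)+tg_1(u)$, with $g_0$ and $g_1$ convergent on that disc.

Fix $0<\eta<1$. By Proposition \ref{prop-continue} and the relation $r_1+w=r_0$, each of the $2m$ series $t^\epsilon\varphi_l$ with $\epsilon\in\{0,1\}$ can be written as
\begin{align}\label{u-expansion}
\sum_{\epsilon'=0}^1\ \sum_{e=0}^{r_0-1}\ \sum_{b=0}^\infty c_{\epsilon',e,b}\,t^{\epsilon'}X^eu^b,\qquad\ord_2c_{\epsilon',e,b}\ge(12-\eta)b-O_\eta(1).
\end{align}

The polynomials $t^{2a+\epsilon}(1-16t)^{n/2-1-a}$, with $0\le a<n/2$ and $\epsilon\in\{0,1\}$, arise from $1,t,\dots,t^{n-1}$ by a unitriangular change of basis. Dividing them by $(1-16t)^{n/2-1}$, we see that
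\[D_n=\pm D\big(u^at^\epsilon\varphi_l:0\le a<n/2,\ \epsilon\in\{0,1\},\ 1\le l\le m\big).\]
Insert \eqref{u-expansion} and expand by multilinearity. Only finitely many terms affect the rows $v_1,\dots,v_M$. Each term is a product of $M$ coefficients $c_{\epsilon',e,b}$ and a determinant of Fourier coefficients of $M$ series $t^{\epsilon'}X^eu^{a+b}$. That determinant is an integer, and it vanishes unless the $M$ series are distinct.

At most $2r_0$ distinct series share the same value of $a+b$. Summing over the columns of a nonzero term, we get
\[\sum(a+b)\ge\frac{M^2}{4r_0}-O(n),\qquad\sum a=\frac{mn^2}4+O(n).\]
By \eqref{parameters}, it follows that
\[\sum b\ge\big(\tfrac{49}{10}-\tfrac74\big)wn^2-O(n)=\tfrac{63}{20}wn^2-O(n).\]
Therefore $\ord_2D_n\ge(12-\eta)\frac{63}{20}wn^2-O_\eta(n)$, and we let $\eta$ tend to $0$.
\end{proof}

\section{$p$-adic properties of $D_n$ for odd $p$}\label{sec-odd}
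At an odd prime two effects compete. The powers of $X$ contribute to the numerator of $D_n$, and the $\Phi_\nu$ contribute to its denominator when the prime is ordinary.

\subsection{Congruences for the powers of $X$}
We use a level $4$ form of the classical congruence $E_2E_{p-1}\equiv E_{p+1}\pmod p$. The same congruence underlies the relation between Atkin's polynomials and supersingular invariants \cite{KZ}. For $r\ge1$ put
\begin{align}
S_p(r):=\sum_{l=1}^{r}(r-l)\Big(n-\frac{l(p+1)}2\Big)_+.
\end{align}

\begin{lemma}\label{lem-Hasse}
Let $p$ be an odd prime. The $\Z$-module spanned by the $t^iX^e$, with $0\le i<n$ and $0\le e<r$, has a basis $\{b_{i,e}\}$ such that $b_{i,e}\in p^{\kappa(i,e)}\Z[[q]]$, where the $\kappa(i,e)$ are nonnegative integers with sum $S_p(r)$.
\end{lemma}
\begin{proof}
Let
\[H(t)=\sum_{i=0}^{(p-1)/2}\binom{2i}i^2t^i.\]
By \eqref{A-series} and Lucas' theorem, $A(t)\equiv H(t)A(t^p)\pmod p$ as power series in $t$. Since $X=t(1-16t)A'(t)/A(t)$, logarithmic differentiation gives
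\[Z:=H(t)X-t(1-16t)H'(t)\in p\Z[[q]].\]
As a polynomial in $t$ and $X$, $Z$ has degree at most $(p+1)/2$ in $t$. Define
\[\kappa(i,e)=\min\Big(e,\Big\lfloor\frac{2(n-1-i)}{p+1}\Big\rfloor\Big),\qquad b_{i,e}=t^iZ^{\kappa(i,e)}X^{e-\kappa(i,e)}.\]
Then $b_{i,e}$ has degree less than $n$ in $t$ and degree $e$ in $X$, and its coefficient of $X^e$ is $t^i+O(t^{i+1})$. So the passage from the $t^iX^e$ to the $b_{i,e}$ is unitriangular.

For $1\le l\le r$, the inequality $\kappa(i,e)\ge l$ holds for exactly $(r-l)(n-l(p+1)/2)_+$ pairs $(i,e)$. Summing over $l$ finishes the proof.
\end{proof}

\subsection{Denominators at the ordinary primes}
For $y\ge0$ let
\begin{align}\label{Omega-defn}
\Omega(y):=\min\big\{3r_1,\ (m-y/2)_+,\ 2r_1+(m-y)_+\big\}.
\end{align}
Write $h_r=1+\frac12+\dots+\frac1r$, with $h_0=0$. Let $\overline{\ord}_pD_n$ be the mean of $\ord_p\iota(D_n)$ over the embeddings $\iota:K\hookrightarrow\C_p$, where $\ord_pp=1$.

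\begin{theorem}\label{thm-odd}
We have
\begin{align*}
\sum_{p>2}\overline{\ord}_pD_n\,\log p\ge{}&\big(r_0(h_{r_0}-1)+3r_1(h_{r_1}-1)-o(1)\big)n^2\\
&-n\sum_po_f(p)\,\Omega(p/n)\log p.
\end{align*}
\end{theorem}
\begin{proof}
Let $N=2v_M+1$, so that $N=2M+O(1)$. Let $b\in\Z[[q]]$. By \eqref{Phi-defn}, the coefficient of $q^v$ in $b\Phi_\nu$ is an integral combination of the numbers $a(l)/l$, where $l\le v$ if $\nu=1$, and $l\le2v+1$ if $\nu=2,3$.

It follows that $\overline{\ord}_pD_n\ge0$ for $p>N$, and that
\[\overline{\ord}_pD_n\,\log p\ge-3r_1n\log N\]
for every $p$. Hence the primes $p\le\sqrt N$ contribute at least $-O(n^{3/2}\log n)$.

Now let $\sqrt N<p\le N$. We take $n$ so large that all such $p$ are unramified in $K$, and we fix an embedding of $K$ in $\C_p$. Apply Lemma \ref{lem-Hasse} with $r=r_0$ to the columns $t^iX^e$, and with $r=r_1$ to each of the three blocks $t^iX^e\Phi_\nu$. This gives
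\[D_n=\pm p^{S_p(r_0)+3S_p(r_1)}D',\]
where $D'$ has the same rows as $D_n$. Its columns are $r_0n$ series in $\Z[[q]]$ and, for each $\nu$, $r_1n$ series in $\Z[[q]]\Phi_\nu$.

Suppose that $a(p)$ is not a unit. Then $\ord_pa(p)\ge1$, and the recursion
\[a(p^{e+1})=a(p)a(p^e)-p^{k-1}a(p^{e-1})\]
gives $\ord_pa(p^e)\ge e$. So every $a(l)/l$ is integral, and $\ord_pD'\ge0$.

Suppose that $a(p)$ is a unit. Since $p^2>N$, every entry of $D'$ has order at least $-1$. A nonintegral entry lies in one of the $3r_1n$ columns involving some $\Phi_\nu$, and in a row with $v_i\ge(p-1)/2$. If $\nu=1$, it lies in a row with $v_i\ge p$. By Proposition \ref{prop-rows}, at most $(M-y)_++O(1)$ rows have $v_i\ge y$. Thus each term in the expansion of $D'$ has at most $n\Omega(p/n)+O(1)$ nonintegral factors.

Averaging over the embeddings, we obtain
\[\overline{\ord}_pD_n\ge S_p(r_0)+3S_p(r_1)-n\,o_f(p)\Omega(p/n)-O(1).\]
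For fixed $l\ge1$, the prime number theorem gives
\[\sum_{\sqrt N<p\le N}\Big(n-\frac{l(p+1)}2\Big)_+\log p\sim\frac{n^2}l.\]
Since $\sum_{l=1}^r(r-l)/l=r(h_r-1)$, the theorem follows.
\end{proof}

\section{The archimedean size of $D_n$}\label{sec-arch}
In this section we fix an embedding of $K$ in $\C$, and $|\cdot|$ is the usual absolute value. For $y>0$ let $\mathcal C$ be the circle $|q|=e^{-2\pi y}$, with its uniform probability measure $d\mu$, and put
\begin{align}
I(y):=\iint_{\mathcal C\times\mathcal C}\log|t(q)-t(q')|\,d\mu(q)\,d\mu(q').
\end{align}

\subsection{The Bost--Charles integral on $\Gamma_0(4)$}
Let $\phi$ be Euler's function. For $0\le x\le1$ put
\[\psi(x):=\arccos x-x\sqrt{1-x^2}=\int_x^12\sqrt{1-v^2}\,dv,\]
and let $\psi(x)=0$ for $x>1$.

\begin{lemma}\label{lem-I}
We have
\[I(y)=-2\pi y+4\pi\sum_{c>0,\ 4\mid c}\frac{\phi(c)}{c^2}\psi(cy).\]
\end{lemma}
\begin{proof}
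Let $q'=e^{2\pi iz}\in\mathcal C$. The zeros of $t(q)-t(q')$ in the unit disc are simple. They are $q'$ and the points $e^{2\pi i\gamma z}$, where $\gamma\in\Gamma_0(4)$ runs over one matrix for each bottom row $(c,d)$ with $c>0$. Jensen's formula gives
\[\int_{\mathcal C}\log|t(q)-t(q')|\,d\mu(q)=\log|t(q')|+2\pi\sum_{(c,d)}\Big(\frac y{|cz+d|^2}-y\Big)_+.\]
Since $t/q$ has no zeros in the disc, the mean of $\log|t(q')|$ is $-2\pi y$. Integrating over $0\le\RE z\le1$ and unfolding the sum over $d$, we find that a given $c$ contributes
\[2\pi\phi(c)\int_{-\infty}^\infty\Big(\frac y{c^2(x^2+y^2)}-y\Big)_+dx=\frac{4\pi\phi(c)}{c^2}\psi(cy).\qedhere\]
\end{proof}

The next estimate is of the kind introduced by Bost and Charles \cite{BC} and used in \cite[\S7]{CDT}. We include a direct proof of the case that we need.

\begin{lemma}\label{lem-BC}
For every fixed $y>0$,
\[\log|D_n|\le\Big(\pi ym^2+\frac m2I(y)+o(1)\Big)n^2.\]
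\end{lemma}
\begin{proof}
Write $I=I(y)$. Its integrand is bounded above, and hence integrable by Lemma \ref{lem-I}. Divide $\mathcal C$ into $n$ equal arcs, choose a point $q_a$ on the $a$-th arc, and put $\zeta_a=t(q_a)$. The mean of $\sum_{a\ne b}\log|\zeta_a-\zeta_b|$ over all choices is $(I+o(1))n^2$. We fix a choice for which the sum is at least its mean.

The polynomials $L_a(t)=\prod_{b\ne a}(t-\zeta_b)$ form a basis of the polynomials of degree less than $n$. Their determinant with respect to $1,t,\dots,t^{n-1}$ has absolute value
\[V=\prod_{a<b}|\zeta_a-\zeta_b|\ge\exp\big((I/2-o(1))n^2\big).\]

For $\eta>0$ and $q\in\mathcal C$ put
\[U_\eta(q)=\int_{\mathcal C}\log\max\big(|t(q)-t(q')|,\eta\big)\,d\mu(q').\]
This function is continuous, and its mean $I_\eta$ tends to $I$ as $\eta\to0$. By uniform convergence of Riemann sums,
\[\log|L_a(t(q))|\le n\big(U_\eta(q)+o(1)\big)\]
uniformly in $a$ and $q\in\mathcal C$.

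Choose a polynomial $T(q)$ with $|\RE T-U_\eta|\le\eta$ on $\mathcal C$, and let $g=\exp(T(0)-T)$. Then $g(0)=1$, and $\log|g|\le I_\eta-U_\eta+2\eta$ on $\mathcal C$. So each of the $M$ series $g^nL_a(t)\varphi_l$ is bounded on $\mathcal C$ by $\exp(n(I_\eta+2\eta+o(1)))$.

The determinant $D$ of these series has absolute value $V^m|D_n|$. By Cauchy's inequality,
\[\log(V^m|D_n|)\le\log M!+2\pi y\sum_{i=1}^Mv_i+Mn\big(I_\eta+2\eta+o(1)\big).\]
Proposition \ref{prop-rows} gives $\sum v_i=M^2/2+O(M)$. Inserting the lower bound for $V$ and letting $\eta\to0$, we obtain the lemma.
\end{proof}

\subsection{An explicit bound}
In the rest of the paper $\gamma$ denotes Euler's constant. Define $\Xi(x)$ for $x>0$ by
\begin{align}\label{Xi-defn}
\sum_{l=1}^\infty\frac{\psi(l/x)}l=\frac\pi2\Big(\log\frac x2+\gamma-\frac12\Big)+\Xi(x).
\end{align}

\begin{lemma}\label{lem-Xi}
We have $0\le\Xi(x)\le2/x$ for all $x>0$, and $\Xi(x)\le2(1-\log x)$ for $x\le1$.
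\end{lemma}
\begin{proof}
For $x\le1$ the left side of \eqref{Xi-defn} vanishes, and the last assertion follows at once.

Let $\chi(v)=2\sqrt{1-v^2}$. The left side of \eqref{Xi-defn} equals $\int_0^1\chi(v)h_{\lfloor vx\rfloor}\,dv$, and
\[\int_0^1\chi(v)\,dv=\frac\pi2,\qquad\int_0^1\chi(v)\log v\,dv=-\frac\pi2\Big(\log2+\frac12\Big).\]
Hence, with $R(b)=\int_0^b(h_{\lfloor v\rfloor}-\log v-\gamma)\,dv$, we have
\[\Xi(x)=\int_0^1\chi(v)R'(vx)\,dv=\frac1x\int_0^1R(vx)\,(-\chi'(v))\,dv.\]
The weight $-\chi'$ is nonnegative and has integral $2$, so it remains to check that $0\le R\le1$.

For an integer $l\ge0$ and $l\le b\le l+1$ we have
\[R(b)=b(h_l-\gamma-\log b)+b-l.\]
This is concave in $b$. It is nonnegative at the endpoints, because $h_l-\gamma>\log l$ for $l\ge1$. So $R\ge0$. On the other hand $h_l-\gamma<\log(l+1)$, and therefore
\[R(b)\le b\log\frac{l+1}b+b-l\le1.\qedhere\]
\end{proof}

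\begin{theorem}\label{thm-arch}
For every embedding of $K$ in $\C$ we have
\[\log|D_n|\le\big(m\log m+0.491m+3.23+o(1)\big)n^2.\]
\end{theorem}
\begin{proof}
Take $y=1/(\pi m)$, and put $B=1/(4y)=\pi m/4$. Since $m\ge70$, we have $B>54$. Now let $\mu$ denote the M\"obius function. Then
\[\frac{\phi(4b)}{(4b)^2}=\frac1{8b}\sum_{d\mid b,\ d\text{ odd}}\frac{\mu(d)}d.\]
By Lemma \ref{lem-I}, the coefficient of $n^2$ in Lemma \ref{lem-BC} is therefore
\begin{align}\label{arch-1}
m-1+B\sum_{d\text{ odd}}\frac{\mu(d)}{d^2}\sum_{l=1}^\infty\frac{\psi(ld/B)}l.
\end{align}
We have
\[\sum_{d\text{ odd}}\frac{\mu(d)}{d^2}=\frac8{\pi^2},\qquad-\sum_{d\text{ odd}}\frac{\mu(d)\log d}{d^2}=\frac8{\pi^2}c_0,\]
where
\[c_0=-\frac{\zeta'(2)}{\zeta(2)}-\frac{\log2}3=0.33891\ldots.\]
So by \eqref{Xi-defn}, the quantity \eqref{arch-1} equals
\begin{align}\label{arch-2}
m\Big(\log m+\log\frac\pi8+\gamma+\frac12+c_0\Big)-1+B\sum_{d\text{ odd}}\frac{\mu(d)}{d^2}\Xi(B/d).
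\end{align}
Here $\log(\pi/8)+\gamma+\frac12+c_0<0.4815$.

As $\Xi\ge0$, we may drop the terms with $\mu(d)\ne1$. The only odd $d<33$ that remain are $1$, $15$ and $21$. By Lemma \ref{lem-Xi},
\[\frac B{d^2}\Xi(B/d)\le\begin{cases}2/d,&d\le B,\\2B\big(1+\log(d/B)\big)/d^2,&d\ge B.\end{cases}\]
This majorant decreases in $d$. Its sum over odd $d\ge33$ is at most half of its integral over $[31,\infty)$, that is, at most $\log(B/31)+2$. Using $\log x\le x/e$, we see that the last term of \eqref{arch-2} is at most
\[2\Big(1+\frac1{15}+\frac1{21}\Big)+2+\frac B{31e}<4.23+0.0094m.\]
Substituting this into \eqref{arch-2} completes the proof.
\end{proof}

\section{Densities of ordinary primes}\label{sec-density}

\subsection{Eigenforms of level one}
The three local estimates combine into a single inequality for the ordinary primes.

\begin{prop}\label{prop-weighted}
For all sufficiently large even $n$,
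\begin{align}\label{weighted}
\sum_po_f(p)\,\Omega(p/n)\log p\ge10.15\,wn.
\end{align}
\end{prop}
\begin{proof}
Since $D_n\ne0$, the product formula gives
\[\frac1{[K:\Q]}\sum_{\iota:K\hookrightarrow\C}\log|\iota(D_n)|=\sum_p\overline{\ord}_pD_n\,\log p.\]
By Theorems \ref{thm-2adic}, \ref{thm-odd} and \ref{thm-arch}, the left side of \eqref{weighted} is at least $(\Lambda-o(1))n$, where
\begin{align*}
\Lambda={}&\tfrac{189}5w\log2+r_0(h_{r_0}-1)+3r_1(h_{r_1}-1)\\
&-m\log m-0.491m-3.23.
\end{align*}
From $h_r>\log r+\gamma+\frac1{2r}-\frac1{12r^2}$ we get
\[r(h_r-1)>r(\log r+\gamma-1)+0.49\qquad(r\ge15).\]
We insert the values \eqref{parameters}. The terms in $w\log w$ cancel, because $m=r_0+3r_1$, and we are left with
\begin{align*}
\Lambda&>\Big(\tfrac{189}5\log2+\tfrac52\log\tfrac52+\tfrac92\log\tfrac32-7\log7-7(1-\gamma)-3.437\Big)w-1.27\\
&>(26.2009+2.2907+1.8245-13.6214-2.9595-3.437)w-1.27\\
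&>10.298w-1.27.
\end{align*}
As $w\ge10$, this exceeds $10.17w$.
\end{proof}

\begin{theorem}\label{thm-main}
Let $f\in S_k(\SL(2,\Z))$ be a normalized Hecke eigenform. Then
\begin{align}
\liminf_{x\to\infty}\frac1{\pi(x)}\sum_{p\le x}o_f(p)&>\frac4{25(k-2)},\label{main-natural}\\
\liminf_{x\to\infty}\frac1{\log\log x}\sum_{p\le x}\frac{o_f(p)}p&>\frac6{25(k-2)}.\label{main-log}
\end{align}
\end{theorem}
\begin{proof}
By \eqref{Omega-defn}, $\Omega\le\frac92w$, and $\Omega(y)=0$ for $y\ge14w$. Let $n$ be the largest even integer with $14wn\le x$. Then \eqref{weighted} gives
\[\tfrac92w\log x\sum_{p\le x}o_f(p)\ge\frac{10.15}{14}x-O(1).\]
Since $10.15/63>4/25$, the prime number theorem yields \eqref{main-natural}.

For \eqref{main-log}, note that $v\mapsto\Omega(wv)/w$ is the piecewise linear function on $[0,14]$ with vertices
\[(0,\tfrac92),\quad(5,\tfrac92),\quad(6,4),\quad(7,3),\quad(8,3),\quad(14,0).\]
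Hence $\int_0^\infty\Omega(y)\,dy=\frac{169}4w^2$.

Divide \eqref{weighted} by $n^2\log n$, and sum over the sufficiently large even $n\le x/(14w)$. The right side becomes $(\frac12\cdot10.15w+o(1))\log\log x$. Only primes $p\le x$ occur on the left. If $\Omega(p/n)\ne0$, then $\log n\ge\log p-O(1)$. Moreover, as $p\to\infty$,
\[\sum_{n\text{ even}}\frac{\Omega(p/n)}{n^2}\sim\frac1{2p}\int_0^\infty\Omega(y)\,dy.\]
So the left side is at most
\[\frac{169}8w^2\sum_{p\le x}\frac{o_f(p)}p+o(\log\log x).\]
Since $4\cdot10.15/169>6/25$, we arrive at \eqref{main-log}.
\end{proof}

Let $e_k(p)$ be the dimension of the $p$-ordinary part of $S_k(\SL(2,\Z))$. In other words, it is the number of normalized eigenforms for which $a(p)$ is a unit under a fixed embedding $\overline\Q\hookrightarrow\C_p$.

\begin{corollary}\label{cor-rank}
For every $k$ with $S_k(\SL(2,\Z))\ne0$ we have
\[\liminf_{x\to\infty}\frac1{\pi(x)}\sum_{p\le x}e_k(p)>\frac1{150}.\]
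\end{corollary}
\begin{proof}
Grouping the eigenforms into Galois orbits shows that $e_k(p)=\sum_fo_f(p)$. When the space is nonzero, its dimension is at least $(k-2)/24$. It remains to sum \eqref{main-natural} over $f$.
\end{proof}

\subsection{Ramanujan's tau function}
For $f=\Delta$, the function $o_f$ is the indicator function of the ordinary primes. Theorem \ref{thm-main} with $k=12$ therefore takes the following form.

\begin{theorem}\label{thm-Delta}
We have
\[\liminf_{x\to\infty}\frac{\#\{p\le x:p\nmid\tau(p)\}}{\pi(x)}>\frac2{125},\qquad\liminf_{x\to\infty}\frac1{\log\log x}\sum_{\substack{p\le x\\p\nmid\tau(p)}}\frac1p>\frac3{125}.\]
\end{theorem}

If no prime were ordinary, then $n$ would divide $\tau(n)$ for every $n$. The second bound in Theorem \ref{thm-Delta} limits how often this can happen. With a smaller exponent, the next result could also be derived from \eqref{WYZ-bound}.

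\begin{theorem}\label{thm-divides}
For $x\ge3$ we have
\[\#\{n\le x:\tau(n)\ne0,\ n\mid\tau(n)\}\ll\frac x{(\log x)^{3/125}}.\]
\end{theorem}
\begin{proof}
Let $\mathcal P$ be the set of ordinary primes $p$ with $(\log x)^3<p\le x$. By Brun's sieve \cite[Theorem 2.2]{HR} and Theorem \ref{thm-Delta}, there is $c>3/125$ such that the number of $n\le x$ with no prime factor in $\mathcal P$ is
\[\ll x\prod_{p\in\mathcal P}\Big(1-\frac1p\Big)\ll\frac{x\log\log x}{(\log x)^c}.\]

Now suppose that $n\mid\tau(n)$, that $\tau(n)\ne0$, and that some $p\in\mathcal P$ divides $n$. Since $\tau(p^e)\equiv\tau(p)^e\not\equiv0\pmod p$, there is a prime power $\ell^e$ exactly dividing $n$ with $\ell\ne p$ and $p\mid\tau(\ell^e)$. The nonzero integer $\tau(\ell^e)$ has $O(\log x)$ prime factors, and $n$ is a multiple of $p\ell^e$. So the number of such $n\le x$ is
\[\ll\sum_{\ell^e\le x}\frac{x\log x}{\ell^e(\log x)^3}\ll\frac{x\log\log x}{(\log x)^2}.\]
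Adding the two bounds proves the theorem.
\end{proof}

\end{document}
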